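\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\bF}{\mathbf F}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Reg}{Reg}\DeclareMathOperator{\diag}{diag}

\begin{document}
\begin{center}
{\LARGE Beilinson's conjecture for elliptic curves\\[3pt]
over ring class fields of $\Q(\sqrt{-3})$\par}
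\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The conjectures of Bloch, Beilinson and Zagier express the value $L(E,2)$ of an elliptic curve over a number field as a determinant of regulators on $K_2$, and hence through elliptic dilogarithms. For curves over $\Q$ without complex multiplication, such formulas are known over abelian extensions of $\Q$, where each factor of the $L$-function needs a single regulator. We prove a Galois-equivariant formula for the twist of any elliptic curve over $\Q$ by any ring class character of $\Q(\sqrt{-3})$, where a determinant of size two is needed. This gives the weak form of Beilinson's conjecture for these twists, under a local condition at the primes of potentially multiplicative reduction, and a regulator formula over every pure cubic field. The elements of $K_2$ are sums of symbols of Borcherds products. They are attached to coherent cohomology classes on a Hermitian modular fourfold, and the determinant comes from Serre duality.
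\end{abstract}

\section{Introduction}

This article concerns the elliptic counterpart of Zagier's polylogarithm conjecture in weight two. The dilogarithm on $K_3$ of a number field computes its zeta value at $2$. In the same way, the elliptic dilogarithm on $K_2$ of an elliptic curve $E$ should compute $L(E,2)$ \cite{Bloch,GZ}.

We first recall the case of the base field $\Q$. For a smooth projective curve $C$ over a number field, let $K_2(C)_\Q$ be the kernel of the tame symbols on $K_2$ of its function field, tensored with $\Q$. An element $\xi=\sum\{u_i,v_i\}$ defines a real cohomology class on $C(\C)$, represented by
\[
 r(\xi)=\sum\bigl(\log|u_i|\,d\arg v_i-\log|v_i|\,d\arg u_i\bigr).
\]
We call $\xi$ integral if it extends to a regular proper model of $C$. For $E/\Q$, Beilinson's theorem \cite{Beilinson,SS} and modularity give an integral $\xi$ and a rational cycle $\gamma$ with
\begin{equation}\label{eq:Be}
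 \frac1{2\pi}\int_\gamma r(\xi)=\frac{L(E,2)}{\pi^2}.
\end{equation}
Over a field of degree $d$, the weak form of Beilinson's conjecture asks for $d$ integral elements whose $d\times d$ matrix of such periods has determinant $\pi^{-2d}L(E,2)$. By Bloch's formula, these periods are given by values of the elliptic dilogarithm at algebraic points \cite{Bloch,GL}. Beilinson's theorem also applies over abelian extensions of $\Q$; see \cite{Brunault}.

The next fields to consider are the class fields of an imaginary quadratic field $K$. Deninger \cite{Deninger} treated the Hecke characters of $K$, and Sato \cite{Sato} recently proved the enhanced dilogarithm formula of Zagier and Gangl for its partial zeta values. All of these results start from Eisenstein classes, and concern $L$-functions with a simple zero. If $\chi$ is a finite order character of $K$, then $L(E/K,\chi,s)$ has a double zero at $s=0$, and in general it does not factor. For determinants of this kind there is numerical evidence on other motives \cite{DJZ,ABH}. As far as we know, no regulator formula has been proved for the twist of a non-CM elliptic curve by an irreducible Artin representation of dimension greater than one. We prove one for all ring class characters of $\Q(\sqrt{-3})$.

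From now on $K=\Q(\sqrt{-3})$. Let $H\subset\C$ be an extension of $K$ contained in a ring class field, put $\mathcal G=\Gal(H/K)$, and let $E/\Q$ be an elliptic curve. For a character $\chi$ of $\mathcal G$, a cycle $\gamma$ on $E(\C)$ and $\xi,\xi'\in K_2(E_H)_\Q$, put
\[
 r_{\gamma,\chi}(\xi)=\sum_{\sigma\in\mathcal G}\frac{\chi(\sigma)}{2\pi}\int_\gamma r(\sigma\xi),\qquad
 \Reg_\chi(\xi,\xi')=\det\begin{pmatrix}r_{\gamma_1,\chi}(\xi)&r_{\gamma_1,\chi}(\xi')\\ r_{\gamma_2,\chi}(\xi)&r_{\gamma_2,\chi}(\xi')\end{pmatrix}.
\]
Here $\gamma_1,\gamma_2$ is a basis of $H_1(E(\C),\Z)$ with $\gamma_1\cdot\gamma_2=1$. We extend these maps linearly to complex coefficients.

\begin{theorem}\label{thm:main}
\emph{(i)} There are finitely many $\xi_j,\xi_j'\in K_2(E_H)_\Q$ such that, for every character $\chi$ of $\mathcal G$,
\[
 \sum_j\Reg_\chi(\xi_j,\xi_j')=\pi^{-4}L(E/K,\chi,2).
\]

\emph{(ii)} Suppose that $E$ does not have complex multiplication by $K$. Fix $\chi$, and let $k=K(\chi)$. There are $\xi,\xi'\in K_2(E_H)_\Q\otimes k$ such that
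\[
 \Reg_\chi(\xi,\xi')=\pi^{-4}L(E/K,\chi,2).
\]
The equality remains true when an element of $\Gal(k/K)$ is applied to $\chi$ and to the coefficients of $\xi,\xi'$.

\emph{(iii)} Suppose moreover that $\chi^2$ is nontrivial on the decomposition group of every prime of $K$ at which $j(E)$ is not integral. Then $\xi$ and $\xi'$ can be chosen integral.
\end{theorem}

Parts (ii) and (iii) are the weak form of Beilinson's conjecture for $h^1(E/K)\otimes\chi$ at $s=2$, with coefficients in $k$. The curves excluded in (ii) are covered by Deninger's theorem. The condition in (iii) is empty if $j(E)\in\Z$, and for any $E$ it holds when $\chi$ is sufficiently ramified at the bad primes.

\begin{corollary}\label{cor:cubic}
Let $E/\Q$ be an elliptic curve, let $m>1$ be a cubefree integer, and put $L=\Q(\sqrt[3]m)$. Then $\pi^{-6}L(E/L,2)$ is a finite sum of regulator determinants of triples in $K_2(E_L)_\Q$. Two determinants suffice unless $E$ has complex multiplication by $K$. The triples can be chosen integral if every prime in the denominator of $j(E)$ divides $m$.
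\end{corollary}

We do not prove integrality without the local condition, and we prove no upper bound for the rank of $K_2$. Remark~\ref{rem:K} explains the restriction on $K$.

Here is the idea of the proof. Let $S$ be a Hermitian modular fourfold for $\mathrm U(2,2)$. The line bundle $\omega^2$ of weight two is a square root of its canonical bundle, so Serre duality gives a rational bilinear form on the middle cohomology of $\omega^2$. A theta lift sends a harmonic form $\eta$ on a Shimura curve $X$ for $\mathrm U(1,1)$ to a class $\Theta(\eta)$ in this cohomology. We compute the pairing of two such classes in two ways. By the Rallis inner product formula, it is $L(E/K,\chi,2)$ times elementary factors. On the other hand, it is a sum of products $\langle\lambda,\Theta(\eta)\rangle\langle\lambda',\Theta(\eta')\rangle$ with $\lambda,\lambda'$ rational. We show that each factor is a regulator.

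For this, a vanishing theorem represents $\lambda$ by a function $\sum f_i(\tau_1)f_i'(\tau_2)$ on the products of modular curves in $S$. The $f_i,f_i'$ have Borcherds products $\Psi(f_i),\Psi(f_i')$ on $X$, and we form $\sum\{\Psi(f_i),\Psi(f_i')\}$. Its tame symbols at the Heegner points vanish because $\lambda$ extends over the boundary of $S$.

The use of symbols of Borcherds products to construct motivic classes was proposed by Ma \cite{Ma}. That the rational structure of automorphic cohomology should encode regulators is the idea of Prasanna and Venkatesh \cite{PV}. The results of Duke--Li and Ehlen on forms of weight one \cite{DL,Ehlen} are a one-dimensional model for our regulator formula.

Section~\ref{sec:four} proves the vanishing theorem. Section~\ref{sec:theta} constructs $\Theta(\eta)$ and computes its pairing. Section~\ref{sec:symbols} constructs the elements of $K_2(X)$ and computes their regulators. Section~\ref{sec:descent} transfers them to $E_H$ and proves the results above.

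\section{Coherent cohomology of the Hermitian modular fourfold}\label{sec:four}

In this section, we show that the middle cohomology in weight two comes from products of modular curves (Proposition~\ref{prop:gen}). We write $\mathcal O$ for the ring of integers of $K$, $e(z)=e^{2\pi iz}$, and $*$ for the conjugate transpose.

\subsection{Definitions and rational structures}

The group $G'=\mathrm U(2,2)$ acts on
\[
 \mathcal H=\{\tau\in M_2(\C): Y=(\tau-\tau^*)/2i>0\}
\]
by $\tau\mapsto(g_{11}\tau+g_{12})(g_{21}\tau+g_{22})^{-1}$. Put $q^T=e(\tr T\tau)$ and $\Gamma=\mathrm{SU}(2,2)(\mathcal O)$. Let $S=\Gamma(N)\backslash\mathcal H$, where $N$ is a sufficiently divisible multiple of $3$. Let $\bar S$ be a smooth projective toroidal compactification whose boundary $\partial\bar S$ has simple normal crossings. Let $\omega$ be the canonical extension of the line bundle with automorphy factor $\det(g_{21}\tau+g_{22})$. It is nef and big.

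Each $\tau$ defines a norm $\|\cdot\|_\tau$ on $\C^4$ which majorizes the skew-Hermitian form. On the standard isotropic plane $K^2$, it is given by $\|v\|_\tau^2=v^*Y^{-1}v$. For a primitive isotropic vector $v\in\mathcal O^4$, taken up to units, put
\[
 t_v=\|v\|_\tau^{-2},\qquad t=\max_v t_v.
\]
The function $t$ is proper on $S$, and is comparable with $\tr Y$ on a Siegel set. Since $\mathcal O$ is principal, $\Gamma$ is transitive on the isotropic lines and on the isotropic planes.

Let $d\tau$ be the wedge product of the four $d\tau_{ij}$. The form $(2\pi i)^4d\tau$ identifies $\omega^4(-\partial\bar S)$ with $\Omega^4_{\bar S}$. Put
\[
 \mathsf H=H^2(\bar S,\omega^2(-\partial\bar S))=H^2(\bar S,\Omega^4\otimes\omega^{-2}).
\]
This is the Serre dual of $H^2(\bar S,\omega^2)$. A $\db$-closed $(0,2)$-form with values in $\omega^2$ defines a class in $H^2(\bar S,\omega^2)$ if it grows polynomially in $t$, and a class in $\mathsf H$ if it decreases rapidly. The Serre pairing is then
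\[
 \langle\lambda,\alpha\rangle=\int_S\lambda\wedge\alpha\wedge d\tau;
\]
see \cite[\S3]{Harris}. In particular, $\mathsf H$ carries a symmetric bilinear form.

The group $\Aut(\C/K)$ acts on modular forms of level $N$ through their Fourier coefficients. If $\sigma(e(1/N))=e(\nu/N)$, then
\begin{equation}\label{eq:rec}
 \sigma(f|g)=\sigma(f)|g^\sigma\qquad(g\in\Gamma/\Gamma(N)),
\end{equation}
where $g^\sigma$ is obtained by multiplying $g_{12}$ by $\nu$ and $g_{21}$ by $\nu^{-1}$ \cite[\S\S9--10]{Shimura}. This gives a model over $K$ of $\omega$ and of the Baily--Borel compactification. The form $(2\pi i)^4d\tau$ is $K$-rational, being a $K$-multiple of a wedge product of forms $d\log q^T$. The space $\mathsf H$ and its bilinear form can be computed on any resolution of this model, so they are defined over $K$.

\subsection{A vanishing theorem}

Let $D\subset S$ be the image of the $\Gamma$-orbit of the Siegel half-space $\tau_{12}=\tau_{21}$. Let $Z\subset S$ be the image of the $\Gamma$-orbit of the diagonal $\tau=\diag(\tau_1,\tau_2)$. We write $\tau_j=u_j+iy_j$ and $q_j=e(\tau_j)$. Dern and Krieg \cite{DK} constructed a modular form $\Delta_9$ of weight $9$ for $\Gamma$ whose divisor is $D$, with multiplicity one.

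The three branches $\tau_{12}=e(j/3)\tau_{21}$ of $D$ contain the diagonal. The normal derivative of $\Delta_9$ along the Siegel half-space is therefore a nonzero Siegel form of weight $10$ which vanishes on the diagonal. Hence it is a multiple of Igusa's cusp form, whose divisor is twice the orbit of the diagonal \cite{Igusa}. This divisor is cut out by the other branches of $D$. It follows that $Z$ is smooth, that $D$ is smooth outside $Z$, and that exactly three branches of $D$ pass through $Z$.

A section $F$ of $\Omega_Z^2\otimes\omega^{-2}$ pulls back by $g\in\Gamma$ to a form $(2\pi i)^2F_g\,d\tau_1\wedge d\tau_2$ on the diagonal. If $F$ is algebraic, then $F_g$ is a finite sum of products of weakly holomorphic modular functions of level $N$ in $\tau_1$ and in $\tau_2$.

\begin{proposition}\label{prop:gen}
For every $K$-rational $\lambda\in\mathsf H$, there is a $K$-rational algebraic section $F$ of $\Omega_Z^2\otimes\omega^{-2}$ such that
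\begin{equation}\label{eq:gen}
 \langle\lambda,\alpha\rangle=\frac1{(2\pi i)^2}\int_ZF\wedge\alpha
\end{equation}
for every compactly supported $\db$-closed $(0,2)$-form $\alpha$ on $S$ with values in $\omega^2$.
\end{proposition}

\begin{proof}
The branches of $D$ which reach a given zero-dimensional cusp have equations $q^T=\text{const}$ in the coordinates of that cusp. Refine the fan so that each of the corresponding linear forms $\tr TY$ has constant sign on each cone. At a point of a boundary stratum, only branches whose linear form vanishes on the cone of that stratum occur. So $\bar D$ is locally the product of a divisor in the stratum with the normal polydisc. In particular, $\bar Z$ is smooth and transverse to the boundary.

Let $\tilde S$ be the blow-up of $\bar S$ along $\bar Z$, with exceptional divisor $R$. The strict transform $\tilde D$ is smooth, and
\[
 \operatorname{div}\Delta_9=\tilde D+3R+B
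\]
has simple normal crossing support, with $B$ supported on the boundary. By the local product structure, the normal derivative of $\Delta_9$ is a section of $\omega^{10}$ on $\tilde D$ with divisor $(2R+B)|_{\tilde D}$. Thus, in additive notation,
\[
 -2\omega+\tfrac13(\tilde D+3R+B)\sim_\Q\omega\ \text{ on }\tilde S,\qquad
 -2\omega+\tfrac13(2R+B)\sim_\Q\tfrac43\omega\ \text{ on }\tilde D.
\]
Both classes are nef and big, the second on every component of $\tilde D$.

Put $B'=\lceil B/3\rceil$ and $\mathcal L=K_{\tilde S}-2\omega+R+B'$. We apply the Kawamata--Viehweg theorem \cite[Theorem~9.1.18]{Laz} to the round-ups of these two $\Q$-divisors. It gives
\[
 H^2(\tilde S,\mathcal L(\tilde D))=0,\qquad H^1(\tilde D,\mathcal L(\tilde D)|_{\tilde D})=0.
\]
Hence $H^2(\tilde S,\mathcal L)=0$. By Serre duality, $H^2(\bar S,\omega^2(-B')\otimes I_{\bar Z})=0$. Therefore the restriction
\[
 H^2(\bar S,\omega^2(-B'))\longrightarrow H^2(\bar Z,\omega^2(-B'))
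\]
is injective, and the dual Gysin map is surjective.

Thus the image of $\lambda$ in $H^2(S,\Omega^4\otimes\omega^{-2})$ is the Gysin image of some $F\in H^0(Z,\Omega^2\otimes\omega^{-2})$. By \eqref{eq:rec}, $Z$ is defined over $K$, so we may choose $F$ to be $K$-rational. The two images agree already in $H^2(\bar S,\Omega^4\otimes\omega^{-2}(n\partial\bar S))$ for large $n$. A form $\alpha$ as in the statement defines a class in the dual of this space, and \eqref{eq:gen} follows.
\end{proof}

\begin{remark}\label{rem:K}
The proof uses that the weight of $\Delta_9$, divided by its multiplicity along $Z$, is larger than two. This is what allows $F$ to be a function on $Z$, without derivatives in the normal directions. It is the only essential use of the choice of $K$.
\end{remark}

\section{A theta class and its Serre pairing}\label{sec:theta}

In this section, we lift harmonic forms on a Shimura curve to $\mathsf H$, and express the pairing of two lifts by an $L$-value (Proposition~\ref{prop:rallis}). The symbol $\sim$ denotes equality up to a nonzero rational factor which does not depend on the harmonic forms.

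\subsection{The construction}

Let $V$ be the split Hermitian plane over $K$, with $Q(x)=(x,x)$, and let $G=\mathrm U(V)$. Let $\mathbb D$ be the disc of negative lines in $V_\R$. For a neat level $U$, the curve $G(\Q)\backslash\mathbb D\times G(\A_f)/U$ has a canonical model over $K$. We denote its compactification by $X$. Its geometric components are modular curves. We write formulas on the component of $1\in G(\A_f)$; on the component of $h$, Schwartz functions are replaced by their translates by $h$. We pass to smaller levels when convenient, since this changes integrals only by rational factors.

For $z\in\mathbb D$, choose unit vectors $e_-\in z$ and $e_+\in z^\perp$. Write $x=(x_1,x_2)\in V^2$ as $e_+b+e_-a$, with row vectors $a,b\in\C^2$. Its Gram matrix is $T(x)=b^*b-a^*a$, and we put $\|x\|^2=|a|^2+|b|^2$. The matrix $A=a^*a$ is a function of $z$. Its differential is the sum of
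\[
 d'A=-a^*b\,\varpi,\qquad d''A=-b^*a\,\bar\varpi,
\]
where $\varpi$ is a unit coframe and $d',d''$ are the operators $\partial,\db$ on $\mathbb D$ in some order.

On $\mathcal H$, let $\Omega$ be the matrix of the differentials of the entries of $\tau^*$. Let $\adj$ denote the adjugate, which is linear on $2\times2$ matrices. Put
\[
 P=\adj(\Omega)\wedge\Omega,\quad P'=\Omega\wedge\adj(\Omega),\quad
 M=\frac{YP}{\det Y},\quad M'=\frac{P'Y}{\det Y}.
\]
The matrices $P,P'$ have trace zero. For a $U$-invariant $\varphi\in\mathcal S(V(\A_f)^2)$ and a harmonic $1$-form $\eta$ on $X(\C)$, define
\begin{align*}
 \Xi_x&=q^{T(x)}e^{-4\pi\tr AY}\bigl(\tr(M\wedge d'A)+\tr(M'\wedge d''A)\bigr),\\
 \Theta(\varphi,\eta)&=\int_{X(\C)}\sum_{x\in V^2}\varphi(x)\,\Xi_x\wedge\eta.
\end{align*}
The integral converges because $\eta$ decreases rapidly at the cusps. Let $\rho$ be the Weil representation of $G'(\A_f)$ on $\mathcal S(V(\A_f)^2)$, with trivial splitting characters.

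\begin{lemma}\label{lem:theta}
The form $\Theta(\varphi,\eta)$ is a $\db$-closed cusp form with values in $\omega^2$, and $\Theta(\varphi,\eta)|g=\Theta(\rho(g)^{-1}\varphi,\eta)$ for $g\in G'(\Q)$. Only bases $x$ of $V$ contribute to it.
\end{lemma}

\begin{proof}
The transformation law is immediate for the Siegel parabolic subgroup. For the inversion, note that
\[
 \Xi_x=-e(b\tau b^*-a\tau^*a^*)\,(bMa^*\wedge\varpi+aM'b^*\wedge\bar\varpi).
\]
The Fourier transform in $x$ multiplies this by $|\det\tau|^{-2}$, replaces $\tau$ by $-\tau^{-1}$ in the exponential, and replaces $M,M'$ by $\tau^{-1}M\tau^{*-1}$, $\tau^{*-1}M'\tau^{-1}$. The pullbacks of $M,M'$ by $\tau\mapsto-\tau^{-1}$ are these same matrices times $\det\tau/\overline{\det\tau}$. Poisson summation therefore gives the factor $(\det\tau)^2$.

A $d'$-exact or $d''$-exact form of moderate growth pairs to zero with $\eta$. If $x$ has rank at most one, then $A$ is a scalar function times a constant matrix, and the two terms of $\Xi_x$ are exact in this sense. So only nondegenerate $T(x)$ occur, for every $\varphi$. This proves cuspidality.

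Since $\db Y=i\Omega/2$ and $q^T$ is holomorphic, we may check closedness after replacing $\Omega$ by $dY$ and $\db$ by $d_Y$. Put $C=dY\wedge P$. For every matrix $W$, comparison of entries gives
\[
 3\tr(W\,dY)\wedge P=2WC-\tr(WC).
\]
Taking $W=Y^{-1}$ and $W=A$, we obtain
\[
 3\det Y\cdot d_YM=C+\tr(Y^{-1}C)Y,\qquad
 3\det Y\cdot\tr(A\,dY)\wedge bMa^*=\tr(AC)\,bYa^*.
\]
It follows that
\[
 d_Y\bigl(e^{-4\pi\tr AY}\tr(M\wedge d'A)\bigr)
 =\pm\,d'\Bigl(e^{-4\pi\tr AY}\,\frac{\tr(AC)-\tr(Y^{-1}C)/4\pi}{3\det Y}\Bigr).
\]
By conjugation, the derivative of the other term is $d''$-exact. Hence $\db\Theta=0$.
\end{proof}

On the diagonal, $M=-M'=\diag(-y_1,y_2)\,d\bar\tau_1\wedge d\bar\tau_2/y_1y_2$. With $\psi_j=q_j^{Q(x_j)}e^{-4\pi y_j|a_j|^2}$, the restriction of $\Xi_x$ is therefore
\begin{equation}\label{eq:diag}
 \pm\frac{d\bar\tau_1\wedge d\bar\tau_2}{4\pi y_1y_2}\wedge
 \bigl(\psi_1(d'-d'')\psi_2-\psi_2(d'-d'')\psi_1\bigr).
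\end{equation}
This already has the shape of the regulator of a symbol.

\subsection{The inner product}

Let $X'$ and $\Theta'$ be the curve and the lift attached to $(V,-Q)$. The map $z\mapsto z^\perp$ identifies $X(\C)$ with $X'(\C)$ antiholomorphically. Let $\Sigma\ni3$ be a finite set of primes. Suppose that $U=\prod U_p$, where $U_p$ is the stabilizer of a self-dual lattice for $p\notin\Sigma$.

\begin{proposition}\label{prop:rallis}
There are $\Q$-valued functions $\varphi_1,\dots,\varphi_n$ with the following property. Let $\eta,\eta'$ be harmonic forms of level $U$. Suppose that $\eta$ is a Hecke eigenform outside $\Sigma$, with standard $L$-function $L^\Sigma(s,\eta)$ in the unitary normalization. Then
\[
 \sum_i\langle\Theta(\varphi_i,\eta),\Theta'(\varphi_i,\eta')\rangle
 \sim\frac{\sqrt{-3}}{\pi^4}\,L^\Sigma(3/2,\eta)\int_{X(\C)}\eta\wedge\eta'.
\]
\end{proposition}

\begin{proof}
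We use the Rallis inner product formula \cite[\S1]{GQT}. Let $f,f'$ lie in a cuspidal representation of $G$ and its dual, and suppose that their theta lifts to the split $\mathrm U(1,1)$ vanish. Then the mean value over $G'(\Q)\backslash G'(\A)$ of $\theta(\phi,f)\theta'(\phi',f')$ is a fixed rational multiple of
\begin{equation}\label{eq:rallis}
 \int_{G(\A)}\Bigl(\int_{V(\A)^2}\phi(h^{-1}x)\phi'(x)\,dx\Bigr)\langle hf,f'\rangle\,dh.
\end{equation}
Here $dx$ is the Tamagawa measure, and the same Haar measure $dh$ is used in the lifts and in $\langle f,f'\rangle$. Our representations are tempered, and the integral converges absolutely. Their archimedean components are the discrete series of weight $\pm2$. These are lifts of the trivial representation of the compact group $\mathrm U(2)$, so they do not lift to $\mathrm U(1,1)$ \cite{Paul}. Thus the hypothesis holds.

\emph{The finite places.} For $p\notin\Sigma$, let $\varphi_p$ be the characteristic function of the square of the self-dual lattice. For $p\in\Sigma$, the group $G(\Q_p)$ acts freely and properly on the bases of $V_p$. Let $\varphi_p$ be the characteristic function of the $U_p$-orbit of a compact open local slice. The inner integral at $p\in\Sigma$ is then a multiple of the characteristic function of $U_p$. Give $U$ volume one. The measure $dx$ is a rational multiple of the product of Lebesgue measure and the measure giving $\widehat{\mathcal O}^4$ volume one. By the unramified calculation \cite{Li}, the finite places contribute a nonzero rational multiple of
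\begin{equation}\label{eq:fin}
 \frac{L^\Sigma(3/2,\eta)}{L^\Sigma(3,\varepsilon_K)\zeta^\Sigma(4)}\sim\frac{L^\Sigma(3/2,\eta)}{\sqrt3\,\pi^7},
\end{equation}
where $\varepsilon_K$ is the quadratic character of $K$.

\emph{The real place.} At $\tau=i$ we have $M=P$ and $M'=P'$. The entries of $P$ have zero wedge product with those of $P'$, and
\begin{equation}\label{eq:PP}
 P_{kl}\wedge P_{mn}=-P'_{kl}\wedge P'_{mn}=\pm2(2\delta_{kn}\delta_{lm}-\delta_{kl}\delta_{mn})\,d\bar\tau.
\end{equation}
Passing from $Q$ to $-Q$ exchanges $a$ with $b$, and $\varpi$ with $\bar\varpi$. So the terms with $P$ pair the trace-free part of $a^*b\,e^{-2\pi\|x\|^2}$ with its conjugate transpose. The terms with $P'$ do the same with $a,b$ exchanged.

Let $h_r$ be the hyperbolic rotation with entries $\cosh r$ and $\sinh r$. We have
\[
 \|h_{r/2}x\|^2+\|h_{-r/2}x\|^2=2\cosh r\,\|x\|^2.
\]
The inner integral at $h_r$ is thus a Gaussian moment. The contractions within each trace-free factor vanish, and its value is $3(4\pi\cosh r)^{-2}(4\cosh r)^{-4}$. The matrix coefficient of the vector of weight $\pm2$ is $\cosh^{-2}r$. We choose $dh$ to induce $|\varpi\wedge\bar\varpi|=\sinh2r\,dr\,d\theta$ on $\mathbb D$. Since $\int_0^\infty\cosh^{-8}r\,\sinh2r\,dr=1/3$, the real place contributes a nonzero rational multiple of $\pi^{-1}$.

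\emph{Comparison with the Serre pairing.} Write $\eta=f_+\bar\varpi+f_-\varpi$ and $\eta'=f'_+\varpi+f'_-\bar\varpi$. Because of the opposite signs in \eqref{eq:PP}, the Petersson products occur in the combination
\[
 \langle f_+,f'_+\rangle-\langle f_-,f'_-\rangle\sim i\int_{X(\C)}\eta\wedge\eta'.
\]
The components of the Shimura variety of $G'$ have equal measure. They are represented by finitely many elements $m_i$ of the Levi subgroup $\mathrm{GL}_2(\A_{K,f})$. Put $\varphi_i=\rho(m_i)\varphi$. Then the mean value in the Rallis formula is the average over $i$ of the mean values on $S$ for $\varphi_i$. Finally, the volume of $S$ for $|d\tau\wedge d\bar\tau|/(\det Y)^4$ is a rational multiple of $\pi^4c_1(\omega)^4$, hence of $\pi^4$. The product of $\pi^4$, $i$, $\pi^{-1}$ and \eqref{eq:fin} is the stated constant.
\end{proof}

\section{Symbols of Borcherds products}\label{sec:symbols}

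In this section, we attach an element of $K_2(X)_\Q\otimes K$ to a rational class $\lambda\in\mathsf H$ (Proposition~\ref{prop:xi}). We then identify its regulator with $\langle\lambda,\Theta\rangle$ (Proposition~\ref{prop:reg}).

\subsection{Borcherds products and their values at Heegner points}

We regard $(V,Q)$ also as a rational quadratic space of signature $(2,2)$. Let
\[
 f(\tau;x)=\sum_nc(n,x)q^n
\]
be a weakly holomorphic form of weight $0$ for $\mathrm{SL}_2(\Z)$, with values in the Weil representation $\mathcal S(V(\A_f))$. These forms are spanned by those with rational coefficients \cite{McGraw}. Put $c_f(x)=c(-Q(x),x)$, and suppose that $c_f(0)=0$. Let $\mathcal F$ be the standard fundamental domain, and $\mathcal F_T$ its part of height at most $T$. With $\tau=u+iy$, put
\[
 \Phi(f)=\lim_{T\to\infty}\int_{\mathcal F_T}\sum_{x\in V}f(\tau;x)q^{Q(x)}e^{-4\pi y|a|^2}\frac{du\,dy}{y}.
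\]

Suppose that $f$ has rational coefficients. We tensor multiplicative groups with $\Q$, so that denominators may be cleared freely. By \cite[Theorem~13.3]{Borcherds}, $\Phi(f)=-4\log|\Psi(f)|$ for a meromorphic function $\Psi(f)$ on the domain of $\mathrm O(2,2)$. On $\mathbb D$, its divisor is supported at the points $\ell^\perp$, where $\ell\subset V$ is a positive $K$-line. The order at $\ell^\perp$ is $\frac12\sum_{x\in\ell}c_f(x)$.

By \cite[Theorem~A]{HM}, a function with the same absolute value is defined over $\Q$ on the canonical model for $\mathrm{GSpin}(2,2)$. We take its norm to the Shimura variety of $\mathrm{SO}(2,2)$, divide by the degree, and pull back to $X$. This gives $\Psi_K(f)\in K(X)^\times\otimes\Q$, which differs from $\Psi(f)$ by a constant on each component.

We fix the argument of $\Psi(f)$ as follows. At a rational isotropic line, a Borcherds product of any signature $(n,2)$ has an expansion
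\[
 C\,e((\varrho,w))\prod\bigl(1-\zeta\,e((\mu,w))\bigr)^{c},
\]
with roots of unity $\zeta$ and nonzero $\mu$. We call the product \emph{normalized} at this line if $C$ lies in the group $\mu_\infty\R_{>0}$ of numbers with argument in $\pi\Q$. This does not depend on the Weyl chamber or on the rational coordinates. We normalize $\Psi(f)$ at a fixed isotropic line of $V$. Then $f\mapsto\Psi(f)$ is a homomorphism.

\begin{lemma}\label{lem:CM}
Let $\ell$ be a positive $K$-line. Suppose that $c_f(x)=0$ for all $x\in\ell$, and that
\[
 \sum_{x\in\ell}f(\tau;x+x')q^{Q(x)}=0\qquad\text{for all }x'\in\ell^\perp.
\]
Then the value of $\Psi(f)$ at $\ell^\perp$ is a root of unity.
\end{lemma}

\begin{proof}
By the first hypothesis, the integral $\Phi(f)$ converges uniformly near $\ell^\perp$. By the second, its integrand vanishes at $\ell^\perp$. So the value has absolute value one, and it remains to find its argument.

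Let $V_0=\Q^4$ with the sum of four squares. The theta series of $\Z^4$ has no zero in the upper half-plane. Divide the characteristic function of $\widehat\Z^4$ by this series and average over $\mathrm{SL}_2(\Z)$. We obtain a weakly holomorphic form $f_0$ of weight $-2$ with $\sum_{x\in V_0}f_0(\tau;x)q^{Q(x)}=1$. By \cite{McGraw} we may take $f_0$ rational. Let $\tilde\Psi$ be the Borcherds product of $\tilde f=f\otimes f_0$ on $V\oplus V_0$, regarded as a homogeneous function of an isotropic vector $w$.

We can normalize $\tilde\Psi$ at all isotropic lines simultaneously. Indeed, by \cite[Theorem~2.1]{Kudla}, its leading Fourier--Jacobi coefficient at an isotropic plane is a constant times a product of powers of the Dedekind eta function and of Jacobi theta functions with rational characteristics. These factors transform under $\mathrm{SL}_2(\Z)$ with multipliers that are roots of unity, and their leading coefficients lie in $\mu_\infty\R_{>0}$. Hence normalization at one line of the plane implies normalization at all of them. The incidence graph of isotropic lines and planes is connected, since $V\oplus V_0$ has Witt index two.

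The function
\[
 \Psi^\flat(w)=\tilde\Psi(w)\prod_{0\ne x\in\ell\oplus V_0}(x,w)^{-c_{\tilde f}(x)/2}
\]
is holomorphic and nonzero at $\ell^\perp$. We restrict it to the domains of $V_1=V$ and $V_2=\ell^\perp\oplus V_0$. Both spaces are isotropic, and both domains contain $\ell^\perp$.

Let $\tilde f_j$ be the contraction of $\tilde f$ with the theta series of $V_j^\perp$. Then $\tilde f_1=f$, and $\tilde f_2=0$ by hypothesis. On the domain of $V_j$, the factor $(x,w)$ depends only on the projection $x_j$ of $x$ to $V_j$. For $x_j\ne0$, its total exponent is $-c_{\tilde f_j}(x_j)/2=0$. So only the factors with $x\in V_j^\perp$ remain, and the restriction of $\Psi^\flat$ is the quasi-pullback of $\tilde\Psi$. The theta kernel factors on this domain. Comparing the regularized integrals, we see that the quasi-pullback is $C_j\Psi(\tilde f_j)$ for a constant $C_j$; compare \cite{Ma2}.

Now expand $\tilde\Psi$ at an isotropic line of $V_j$. Under the quasi-pullback, the factors which become constant are numbers $1-\zeta$ and limits of $(1-e((x,w)))/(x,w)$. All of them lie in $\mu_\infty\R_{>0}$. Hence $C_1,C_2\in\mu_\infty\R_{>0}$, and the value in question is $C_2/C_1$.
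\end{proof}

\subsection{The element of $K_2$}

Fix a $\Q$-valued $\varphi$, invariant under $\Gamma(N)$, and a $K$-rational $\lambda\in\mathsf H$. Choose $F$ as in Proposition~\ref{prop:gen}, and put
\[
 \bF(\tau_1,\tau_2;x_1,x_2)=\sum_{g\in\Gamma/\Gamma(N)}F_g(\tau_1,\tau_2)\,(\rho(g)^{-1}\varphi)(x_1,x_2).
\]
This is a finite sum $\sum f_i\otimes f_i'$ of products of weakly holomorphic forms of weight $0$. It is antisymmetric, since the element of $\Gamma$ which exchanges the two variables changes the sign of $d\tau_1\wedge d\tau_2$.

The formulas for the generators show that $\sigma\rho(g)\sigma^{-1}=\rho(g^\sigma)$. By \eqref{eq:rec}, we have $\sigma(F_g)=F_{g^\sigma}$. Hence $\bF$ has Fourier coefficients in $K$.

If $\alpha$ depends linearly and $\Gamma$-equivariantly on the Schwartz function, then \eqref{eq:gen} becomes
\begin{equation}\label{eq:gen2}
 \langle\lambda,\alpha(\varphi)\rangle\sim\int_{\mathcal F\times\mathcal F}\alpha(\bF)\wedge d\tau_1\wedge d\tau_2.
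\end{equation}
We write $\bF=\sum_n\bF_n(\tau_2;x_1,x_2)q_1^n$.

\begin{lemma}\label{lem:res}
Suppose that $Q(x)>0$ or $x=0$, and let $x'\in V$ be orthogonal to $x$. Then
\[
 \sum_{x_2\in Kx}\bF_{-Q(x)}(\tau_2;x,x_2+x')\,q_2^{Q(x_2)}=0.
\]
\end{lemma}

\begin{proof}
Let $v=e_1$ be the first vector of the standard plane, and let $\Gamma_v$ be the unipotent radical of its stabilizer in $\Gamma$. This group is generated by the translations with zero $(2,2)$-entry and the Levi elements acting by $x_2\mapsto x_2+cx_1$. Hence the holomorphic function
\[
 \vartheta(\varphi)=\sum_{x_2\in Kx}\varphi(x,x_2+x')\,q^{T(x,x_2)}
\]
is $\Gamma_v$-equivariant in $\varphi$.

Let $\beta$ be a smooth compactly supported function on the upper half-plane. Let $\kappa$ be a smooth function equal to $0$ below a large number $T_0$ and to $1$ above $T_0+1$. Form the equivariant Poincar\'e series $\nu$ of $\kappa(t_v)\beta(\tau_{22})\vartheta\,d\bar\tau_{22}$ over $\Gamma_v\backslash\Gamma$. Since $Q(x)\ge0$, it extends to a smooth form on $\bar S$ with values in $\omega^2$. Moreover, $\db\nu$ has compact support in $S$. So both sides of \eqref{eq:gen2} vanish for $\alpha=\db\nu$.

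We unfold the right-hand side. A translate of the diagonal corresponds to a splitting of $\mathcal O^4$ into two hyperbolic planes, which are orthogonal for $\|\cdot\|_\tau$. On the support of $\kappa\beta$, the only lattice vectors as short as $v$ lie in $Kv$. Hence a translate can meet this support only if $v$ lies in one of the two planes. These translates form a single orbit under the stabilizer of $Kv$. Its Levi factor preserves the diagonal, so they form a single $\Gamma_v$-orbit.

On the diagonal, $t_v=y_1$. After integration in $u_1$ and $y_1$, we are left with a nonzero multiple of the integral of $\beta$ against the sum in the statement. As $\beta$ is arbitrary, the sum is zero.
\end{proof}

By the case $x=0$ and antisymmetry, we can choose the $f_i,f_i'$ with $c_{f_i}(0)=c_{f_i'}(0)=0$. We extend $\Psi$, $\Psi_K$ and the symbol $K$-linearly.

\begin{proposition}\label{prop:xi}
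There is an element $\xi(\lambda,\varphi)\in K_2(X)_\Q\otimes K$ which differs from
\[
 \sum_i\{\Psi_K(f_i),\Psi_K(f_i')\}
\]
over $\overline\Q$ by symbols with one constant entry.
\end{proposition}

\begin{proof}
We first consider $\sum\{\Psi(f_i),\Psi(f_i')\}$ on $X_\C$. By antisymmetry, its tame symbol at $\ell^\perp$ is the value of $\Psi(f)^{\pm1}$, where
\[
 f(\tau;\,\cdot\,)=\sum_{x\in\ell}\bF_{-Q(x)}(\tau;x,\,\cdot\,).
\]
Summing Lemma~\ref{lem:res} over $x\in\ell$ gives the second hypothesis of Lemma~\ref{lem:CM}. For $0\ne x\in\ell$ and $x'=0$, the constant term of the sum in Lemma~\ref{lem:res} is $-c_f(x)$, again by antisymmetry. This gives the first hypothesis. The same applies on every component, because the construction of $\bF$ commutes with $G(\A_f)$.

So the tame symbols are trivial outside the cusps. By Weil reciprocity and the Manin--Drinfeld theorem, they have image zero in $\operatorname{Pic}(X_\C)\otimes\C^\times\otimes K$. Replacing $\Psi$ by $\Psi_K$ does not change this image. The group $\operatorname{Pic}(X_{\overline\Q})\otimes\overline\Q^\times\otimes K$ injects into the preceding one. Hence the tame symbols of the sum in the statement can be cancelled by symbols $\{u,c\}$ with $c\in\overline\Q^\times$. Averaging over the Galois group descends the result to $K$.
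\end{proof}

\subsection{Calculation of the regulator}

\begin{proposition}\label{prop:reg}
For every harmonic form $\eta$,
\[
 \langle\lambda,\Theta(\varphi,\eta)\rangle\sim\frac i\pi\int_{X(\C)}r(\xi(\lambda,\varphi))\wedge\eta.
\]
\end{proposition}

\begin{proof}
The form $\Theta$ does not have compact support, and $\bF$ grows exponentially. We first replace $\Theta$ by a cohomologous form with compact support.

\emph{A majorant.} For a lattice $\Lambda\subset V$, a number $c>0$ and any $n$, we have
\begin{equation}\label{eq:maj}
 \int_{X(\C)}|\eta|\sum_{x_1,x_2\in\Lambda\setminus0}\frac{(1+\|x\|)^ne^{-c\|x\|^2}}{|a_1|\,|a_2|^{1/2}}<\infty,
\end{equation}
where the norm of $\eta$ and the measure are hyperbolic. To see this, bound the reciprocal of the denominator by $|a_1|^{-3/2}+|a_2|^{-3/2}$. On a ball of radius one around $z$, the integral of $|a_j|^{-3/2}$ is $O(\|x_j\|_z^{-3/2})$. The resulting sum grows polynomially as $z$ tends to a cusp, while $\eta$ decreases exponentially.

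\emph{Local primitives.} Write $\Theta=\sum_Tq^T\Theta_T$. We regard $\Theta_T$ as a closed $2$-form on the cone of positive $Y$, by substituting $\Omega=-2i\,dY$. For primitive $v,w$ in the standard plane, put
\[
 h_v\Theta_T=-\int_0^\infty(\iota_{vv^*}\Theta_T)(Y+svv^*)\,ds,\qquad
 \alpha_v=\sum_Tq^Th_v\Theta_T,\qquad
 \beta_{vw}=\sum_Tq^Th_vh_w\Theta_T.
\]
We check convergence for $Y\ge c>0$. Up to a constant,
\[
 \iota_{vv^*}M=\frac{Y\adj(vv^*)\,dY-Y\adj(dY)\,vv^*}{\det Y}.
\]
The first term is $O((1+s/t_v)^{-1})$ at $Y+svv^*$, since $vv^*\adj(vv^*)=0$. The second is bounded, and produces a factor $|av|$ in $bMa^*$. The same holds for $M'$. The Gaussian acquires the factor $e^{-4\pi s|av|^2}$. Integration in $s$ therefore gives
\[
 O(t_v^{3/4}|av|^{-1/2})\quad\text{and}\quad O(|av|^{-1}),
\]
respectively, times a polynomial in $\|x\|$. In $\iota_{vv^*}\iota_{ww^*}M$, each of the two terms is of the first kind in one direction and of the second kind in the other. Also $t_w(Y+svv^*)=O(\tr Y)$ uniformly in $s$ when $w\notin Kv$.

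Only bases $x$ occur, so $xv$ and $xw$ are nonzero, and \eqref{eq:maj} applies. Thus $\alpha_v$ and $\beta_{vw}$ converge and grow polynomially in $\tr Y$, as do their derivatives. The same bounds show that the terms at $s=\infty$ in the homotopy formula vanish. Hence
\begin{equation}\label{eq:cech}
 \db\alpha_v=\Theta,\qquad \db\beta_{vw}=\alpha_w-\alpha_v,\qquad \beta_{vw}+\beta_{wv'}+\beta_{v'v}=0.
\end{equation}
For the last identity, note that each Fourier coefficient of the left-hand side is constant in $Y$. It tends to zero as $Y$ is scaled to infinity, because $|a|$ is bounded below when $T(x)$ is a fixed indefinite matrix.

The operator $h_v$ depends only on the one-parameter unipotent subgroup attached to $v$. So we may transport these definitions by $\Gamma$ to all isotropic $v$ and all orthogonal pairs $v,w$. For other pairs we put $\beta_{vw}=0$.

\emph{Patching.} Choose a $\Gamma$-equivariant partition of unity $(\kappa_v)$ on $\mathcal H$, made from smooth functions of the ratios $t_w/t_v$, with $\kappa_v$ supported in $t_v\ge2t/3$. Put
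\[
 \zeta=\sum_v\kappa_v\alpha_v+\sum_{v,w}\kappa_v\beta_{vw}\,\db\kappa_w.
\]
When $t$ is large, the vectors with $\kappa_v\ne0$ are short. Their inner products are integral and small, hence zero. There \eqref{eq:cech} gives $\db\zeta=\Theta$. So $\Theta-\db\zeta$ has compact support. By reduction theory, $\zeta$ grows polynomially in $t$. Therefore \eqref{eq:gen2} gives
\begin{equation}\label{eq:lim}
 \langle\lambda,\Theta(\varphi,\eta)\rangle\sim\lim_{T\to\infty}\int_{\mathcal F_T\times\mathcal F_T}(\Theta-\db\zeta)(\bF)\wedge d\tau_1\wedge d\tau_2.
\end{equation}

\emph{Passage to the limit.} Average $\Theta(\bF)$ over $u_j$ in the region $y_j>1$, for $j=1,2$. This retains only the coefficient of $q_j^{-Q(x_j)}$ in $\bF$. These coefficients vanish for large $Q(x_j)$ and grow subexponentially in $|Q(x_j)|$. By \eqref{eq:diag} and \eqref{eq:maj}, the averaged form is absolutely integrable on $\mathcal F\times\mathcal F$.

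We apply Stokes' theorem to the term $\db\zeta$. On the face $y_1=T$, only $v=e_1,e_2$ occur, and $\kappa_{e_1},\kappa_{e_2}$ depend only on $y_1/y_2$. The form $\alpha_{e_2}$ is a multiple of $d\bar\tau_1$ on the diagonal, and contributes zero. By their definitions, $\alpha_{e_1}$ and $\beta_{e_1e_2}$ contribute at most a constant times the absolute integral of the averaged form over $y_1>T$. This tends to zero. The face $y_2=T$ is treated in the same way.

We can thus omit $\db\zeta$ in \eqref{eq:lim}. By \eqref{eq:diag} and dominated convergence, the limit is a nonzero rational multiple of
\[
 \frac1\pi\sum_i\int_{X(\C)}\bigl(\Phi(f_i)(\partial-\db)\Phi(f_i')-\Phi(f_i')(\partial-\db)\Phi(f_i)\bigr)\wedge\eta.
\]
Now $\Phi=-4\log|\Psi_K|$ and $(\partial-\db)\log|u|=i\,d\arg u$. A symbol $\{u,c\}$ contributes nothing, since $d\arg u$ pairs to zero with harmonic forms. The proposition follows.
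\end{proof}

\section{Descent to the ring class field}\label{sec:descent}

We now combine the two computations and transfer the classes to $E_H$. This expresses the $L$-value as a sum of determinants. A multiplicity bound then reduces the sum to one term.

\subsection{Transfer and the equivariant formula}

The adjoint group of $G$ is $\mathrm{PGL}_2$. So, for small $U$, a modular parametrization gives a morphism $p:X\to E_K$. The determinant maps $X$ to a Shimura variety of $\mathrm U(1)$, on which an idele $s$ of $K$ acts through $(s/\bar s)^{\pm1}$. These varieties cut out the ring class fields. Thus we also have a $K$-morphism $\delta:X\to\operatorname{Spec}H$, which we view as a map $X(\C)\to\mathcal G$.

Define $p',\delta'$ in the same way on $X'$. Under $X(\C)=X'(\C)$, we have $\delta'=\delta$ and $p'=\bar p$, where the bar is complex conjugation on $E(\C)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(i)]
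Let $\eta_\gamma$ be the harmonic form on $E(\C)$ dual to $\gamma$, and put
\[
 \eta=\chi(\delta)\,p^*\eta_\gamma,\qquad \eta'=\chi(\delta')^{-1}\,p'^*\eta_{\bar\gamma'}.
\]
Then $L^\Sigma(3/2,\eta)=L^\Sigma(E/K,\chi,2)$, since $\chi$ and $\chi^{-1}$ give the same $L$-function. Moreover, $\int\eta\wedge\eta'\sim\gamma\cdot\gamma'$.

Choose $K$-rational classes $\lambda_l,\lambda_l'$ which form dual bases of $\mathsf H$ modulo the radical of its bilinear form. Then
\[
 \langle\Theta,\Theta'\rangle=\sum_l\langle\lambda_l,\Theta\rangle\langle\lambda_l',\Theta'\rangle.
\]
For $j=(i,l)$, let $\xi_j\in K_2(E_H)_\Q\otimes K$ be the transfer of $\xi(\lambda_l,\varphi_i)$ by $(p,\delta)$. Define $\xi_j''$ in the same way from $\lambda_l'$ and $X'$, and let $\xi_j'$ be its image under complex conjugation in $\Gal(H/\Q)$. This conjugation inverts $\mathcal G$, so
\[
 r_{\gamma',\chi}(\xi_j')=-r_{\bar\gamma',\chi^{-1}}(\xi_j'').
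\]

The regulator commutes with transfer. Apply Proposition~\ref{prop:reg} to $X$ and $X'$, and compare with Proposition~\ref{prop:rallis}. After rescaling the $\xi_j$ by elements of $K^\times$, we obtain
\begin{equation}\label{eq:tensor}
 \sum_jr_{\gamma,\chi}(\xi_j)\,r_{\gamma',\chi}(\xi_j')=(\gamma\cdot\gamma')\,\pi^{-4}L^\Sigma(E/K,\chi,2)
\end{equation}
for all $\chi,\gamma,\gamma'$. The missing Euler factors are nonzero, lie in $\Q(\chi)$, and are Galois-equivariant in $\chi$. They are therefore the values of a unit of $\Q[\mathcal G]$. Applying such a unit to the $\xi_j$, we may replace $L^\Sigma$ by $L$ in \eqref{eq:tensor}.

Write $\sum\xi_j\otimes\xi_j'=\mathcal C_1+\sqrt{-3}\,\mathcal C_2$ with $\mathcal C_1,\mathcal C_2$ rational. Compare \eqref{eq:tensor} with the complex conjugate of the identity for $\chi^{-1}$. This shows that \eqref{eq:tensor} holds for $\mathcal C_1$. Antisymmetrizing in $\gamma_1,\gamma_2$ and dividing by two proves (i).
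\end{proof}

\subsection{A multiplicity bound}

Suppose that $E$ does not have complex multiplication by $K$. Let $\mathcal P$ be the direct limit of the spaces $\operatorname{Hom}(J,E)\otimes\Q$, where $J$ runs over the Jacobians of the modular curves for $\mathrm{PGL}_2$. It is a rational model of the finite part of the automorphic representation of $E$.

As a representation of $G(\A_f)$, the space $\mathcal P\otimes K$ is a direct sum of absolutely irreducible representations. Indeed, when a local component becomes reducible, its constituents are cut out in the Kirillov model by the two norm classes in $\Q_p^\times$, and $\Aut(\C/K)$ preserves these classes. Fix a summand $\mathcal P_0$, and let $\pi_f$ be its twist by the character $\chi(\delta)$. It is defined over $k=K(\chi)$.

Let $\mathsf H_\infty$ be the direct limit over $N$ of the quotients of $\mathsf H$ by its radical. Let $\mathcal M$ be the space of complex linear maps
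\[
 \mathcal S(V(\A_f)^2)\otimes\pi_f\longrightarrow\mathsf H_\infty
\]
which are $G(\A_f)$-invariant and $G'(\Q)$-equivariant. With a fixed Haar measure in the definition of $\Theta$, each cycle $\gamma$ gives an element
\[
 m_\gamma:\varphi\otimes p\longmapsto\Theta(\varphi,\chi(\delta)p^*\eta_\gamma).
\]

\begin{lemma}\label{lem:mult}
The space $\mathcal M$ has dimension at most two and is defined over $k$. Its formation commutes with $\Aut(\C/K)$.
\end{lemma}

\begin{proof}
The group $G'(\Q)$ is generated by $\Gamma$ and the Levi subgroup $\mathrm{GL}_2(K)$. On both sides, $\Aut(\C/K)$ commutes with the Levi subgroup, and conjugates the action of $g\in\Gamma$ into that of $g^\sigma$. This proves the rationality assertions, once $\mathcal M$ is known to be finite-dimensional.

Harmonic projection preserves the Serre pairing. So $\mathsf H_\infty$ is a subquotient of the space of square-integrable harmonic forms, which is admissible and semisimple. It suffices to bound the maps into this space. They extend to $G'(\A_f)$-equivariant maps into the discrete spectrum of $G'$. Their values lie in the two types of $\mathrm U(2)\times\mathrm U(2)$ given by $P$ and $P'$, namely the adjoint representations of the two factors.

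Let $\Pi$ be an irreducible constituent of the discrete spectrum which receives such a map. By Howe duality \cite{Howe,GT}, its finite part is the theta lift of $\pi_f$, and the map to this finite part is unique up to a scalar. In particular,
\begin{equation}\label{eq:LPi}
 L^\Sigma(s,\Pi)=L^\Sigma(E/K,\chi,s+\tfrac12)\,\zeta_K^\Sigma(s-\tfrac12)\,\zeta_K^\Sigma(s+\tfrac12).
\end{equation}
The first factor belongs to a cuspidal representation of $\mathrm{GL}_2$ over $K$.

Suppose that $\Pi$ is residual. By \eqref{eq:LPi} and strong multiplicity one for isobaric representations, it is a residue at $s=1/2$ of an Eisenstein series induced from $|\cdot|_K^s\otimes\pi_1$ on $\mathrm{GL}_1\times\mathrm U(1,1)$. Here $\pi_1$ is a discrete series of weight $\pm2$ at infinity. So $\Pi_\infty$ is the Langlands quotient of this induced representation. That quotient is the holomorphic or antiholomorphic representation of scalar weight two. The center of $\mathrm U(2)\times\mathrm U(2)$ has no fixed vector in it, so it contains neither of our two types. This is a contradiction.

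Thus $\Pi$ is cuspidal, and \eqref{eq:LPi} has a pole at $s=3/2$. For a cuspidal representation of a unitary group in four variables, such a pole implies that the theta lift to $\mathrm U(V_1)$ is nonzero for some Hermitian plane $V_1$ \cite[Theorem~B.4]{Liu}. The lift is cuspidal by the tower property. Hence $\Pi$ is not orthogonal to the theta lift of some cuspidal representation $\pi_1$ of $\mathrm U(V_1)$.

The conservation relation \cite{SZ} shows that $V_1\simeq V$ at all finite places, and hence globally. Howe duality gives $\pi_{1,f}\simeq\pi_f$. By base change and multiplicity one for $\mathrm U(1,1)$ \cite[Chapter~11]{Rogawski}, there are at most two such $\pi_1$. Their archimedean components are the discrete series of weight $2$ and $-2$.

This applies to every irreducible subspace $\Pi$ as above, so all of them lie in the span of these two theta lifts. In the Fock model, each of our two isotypic components is generated under $\mathrm U(1,1)$ by its harmonic vectors \cite{Howe}. These are the entries of the trace-free parts of $a^*b$ and $b^*a$, of weights $\pm2$. Hence each theta lift contributes at most one copy of $\Pi_f$, and $\dim\mathcal M\le2$.
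\end{proof}

\subsection{Proof of the remaining assertions}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(ii) and (iii)]
Take $0\ne p\in\mathcal P_0$, and choose $p'\in\mathcal P\otimes K$ which pairs nontrivially with $p$ under the degree pairing. Since $\operatorname{End}(E_K)=\Z$, the integral $\int\eta\wedge\eta'$ is again a $K^\times$-multiple of $\gamma\cdot\gamma'$. So the proof of \eqref{eq:tensor} applies to $p,p'$, and we restore the Euler factors as before.

By Proposition~\ref{prop:reg}, there are $k$-rational linear forms $\mu_j$ on $\mathcal M$ with
\[
 i\,r_{\gamma,\chi}(\xi_j)=\mu_j(m_\gamma).
\]
Indeed, $\mu_j$ is a multiple of $m\mapsto\langle\lambda_l,m(\varphi_i\otimes p)\rangle$. By Lemma~\ref{lem:mult}, all $\mu_j$ are $k$-linear combinations of two of them. The conjugate relations hold for the conjugates of $\chi$. After replacing the $\xi_j'$ by $k$-linear combinations, we may thus assume that \eqref{eq:tensor} has only two terms.

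Put $\mathcal R=(r_{\gamma_i,\chi}(\xi_j))$, $\mathcal R'=(r_{\gamma_i,\chi}(\xi_j'))$, $J=(\gamma_i\cdot\gamma_j)$ and $\Lambda=\pi^{-4}L(E/K,\chi,2)\ne0$. Then $\mathcal R\,{}^t\mathcal R'=\Lambda J$. Hence ${}^t\mathcal RJ\mathcal R'$ is $\Lambda$ times the identity. Its first entry is $\Reg_\chi(\xi_1,\xi_1')$. This proves (ii).

We may project $\xi_1,\xi_1'$ to the $\chi^{-1}$-eigenspace of $\mathcal G$ without changing $\Reg_\chi$. The obstruction to integrality lies in a direct sum of rational lines, one for each prime of $H$ at which $E$ has split multiplicative reduction \cite{BG}. The decomposition group of such a prime acts on its line by signs. Under the hypothesis of (iii), this direct sum has no $\chi^{-1}$-component. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cubic}]
The field $H=K(\sqrt[3]m)$ is dihedral over $\Q$, so it lies in a ring class field. For a cubic character $\chi$ of $\mathcal G$, we have $L(E/L,s)=L(E,s)L(E/K,\chi,s)$.

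Let $\gamma^\pm$ be nonzero cycles on which complex conjugation acts by $\pm1$. Let $\xi\in K_2(E_L)_\Q$ have trace zero. Denote by $u(\xi)$ the period of $r(\xi)/2\pi$ over $\gamma^-$ at the real place, and by $w(\xi)$ its period over $\gamma^+$ at the complex place. The remaining period, over $\gamma^-$ at the complex place, is $-u(\xi)/2$. We find
\[
 r_{\gamma^-,\chi}(\xi)=\tfrac32u(\xi),\qquad r_{\gamma^+,\chi}(\xi)=\pm\sqrt{-3}\,w(\xi).
\]

The two-dimensional representation of $\Gal(H/\Q)$ is spanned by the translates of a vector fixed by complex conjugation. So, for the purpose of computing $\Reg_\chi$, any class in $K_2(E_H)_\Q\otimes K$ can be replaced by $\xi_1+\sqrt{-3}\,\xi_2$ with $\xi_1,\xi_2$ as above. Taking real parts in Theorem~\ref{thm:main}, we write $\pi^{-4}L(E/K,\chi,2)$ as a sum of terms
\[
 u(\xi)w(\xi')-u(\xi')w(\xi).
\]
In the situation of (ii), there are two terms. Adjoining the class of \eqref{eq:Be} to each pair, and rescaling, gives the required triples.

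A prime dividing $m$ is totally ramified in $L$, so $\chi^2$ is nontrivial on its inertia group. The last assertion follows as in the proof of (iii).
\end{proof}

\end{document}
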